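# The largest gaps of β-ensembles and the Dyson constant for every β > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β > 0, we prove that the largest bulk gaps of a β-ensemble converge, after an explicit rescaling, to a Poisson process. The potential need only be $C^3$ near the observation window, and the support may have several cuts and hard edges. The result also covers the circular β-ensemble, and it gives the limit law of the largest bulk gap of the GOE and of real symmetric generalized Wigner matrices. We also prove uniform asymptotics for the probability of an empty arc in the circular β-ensemble. This determines the constant in the large gap asymptotics of $\mathrm{Sine}_\beta$ and proves a conjecture of Forrester.

## 1. Introduction

Fix β > 0. The β-ensemble with potential $V$ is the law on $\lambda_1<\dots<\lambda_N$ with density proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i e^{-\beta NV(\lambda_i)/2}.\tag{1.1}$$
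The circular ensemble CβE has density $(2\pi)^{-N}Z_N^{-1}\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta$, where $Z_N=\Gamma(1+\beta N/2)/\Gamma(1+\beta/2)^N$. Let $\mathsf P_N(\alpha)$ be the probability that CβE has no point in the arc $(-\alpha,\alpha)$. By [KS, Na], the limit
$$\mathsf P(s)=\lim_{N\to\infty}\mathsf P_N(\pi s/N)$$
exists, locally uniformly in $s$. It is the probability that the unit-intensity $\mathrm{Sine}_\beta$ process has no point in a given interval of length $s$. Throughout,
$$\kappa=\frac2\beta-1,\qquad \gamma=\frac14\Big(\frac\beta2+\frac2\beta-3\Big),\qquad \ell=\log N .$$

### 1.1 Previous results

*Largest gaps.* For the CUE and GUE, Ben Arous and Bourgade [BB] found the first-order size of the largest gaps, and Feng and Wei [FW] found their limit law. Charlier [Ch] extended this law to regular analytic potentials at β = 2. These proofs use the determinantal structure.

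Bourgade [Bo] and Landon, Lopatto and Marcinek [LLM] compared Wigner matrices with the Gaussian ensembles. The introduction of [LLM] poses as open problems the first-order limit for the GOE and the analogous questions for arbitrary β and potential. Johnston [Jn] recently proved an upper bound of order $\sqrt{\log N}/N$ for convex $C^4$ potentials and β ≥ 1. I know of no previous limit theorem for the largest gap when β ≠ 2.

*Gap probability.* Dyson [Dy] predicted the leading terms of $\log\mathsf P_N(\alpha)$ and $\log \mathsf P(s)$ in 1962. For fixed α, the expansions of Borot and Guionnet [BG] apply, but they do not reach arcs of length comparable to $1/N$. Valkó and Virág [VV] proved the asymptotics of $\mathsf P(s)$ for all β, up to an undetermined constant factor. That factor was known for β = 2 [Kr, E1, DIKZ] and β = 1, 4 [E2]. Forrester [Fo, §3.1] conjectured its value for all β.

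### 1.2 The gap probability

Put $\tau=\beta/2$, let $\gamma_{\rm E}$ be Euler's constant, and define
$$\varpi(x)=\log\Gamma(1+x)-(x+\tfrac12)\log x+x-\tfrac12\log2\pi-\tfrac1{12x}=O(x^{-3}),$$
$$\Theta=\tau\big(\tfrac1{12}-\zeta'(-1)\big)-\tfrac14\log 2\pi-\tfrac12\log\tau+\frac{\gamma_{\rm E}}{12\tau}+\sum_{j\ge1}\varpi(j\tau),$$
$$C_\beta=3\Theta+\Big(\frac94-\frac{13}{12}\big(\tau+\tau^{-1}\big)\Big)\log2,\qquad 
\mathsf G(R)=R^{\gamma}\exp\Big(-\frac\beta4R^2-\frac{\beta\kappa}2R+C_\beta\Big).$$

**Theorem A.** *Let β > 0 and $\sigma=\sin(\alpha/2)$. Uniformly in $N$ and $\alpha\in(0,\pi)$ with $N\sigma\ge1$,*
$$\log \mathsf P_N(\alpha)=\frac\beta2N^2\log\cos\frac\alpha2-\frac{\beta\kappa}{2}N\operatorname{artanh}\sigma+\gamma\log(N\sigma)+C_\beta+O\Big(\frac1{N\sigma}\Big).\tag{1.2}$$
*Consequently $\mathsf P(s)=\mathsf G(\pi s/2)\,(1+O(1/s))$ as $s\to\infty$.*

The product and inversion formulas for the Stirling modular form $\rho_2$, recalled in [Fo, §2.2], give $\Theta=\frac12\log2\pi-\log\rho_2(1,2/\beta)$. So the logarithm of the constant multiplying $(\pi s)^\gamma$ is
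$$C_\beta-\gamma\log2=\Big(3-\frac43\Big(\frac\beta2+\frac2\beta\Big)\Big)\log2+3\Big(\frac12\log2\pi-\log\rho_2(1,2/\beta)\Big).$$
This is Forrester's conjectured formula. It contains the known values
$$C_1=\tfrac7{24}\log2+\tfrac32\zeta'(-1),\qquad C_2=\tfrac1{12}\log2+3\zeta'(-1),\qquad C_4=-\tfrac43\log2+\tfrac32\zeta'(-1).$$

### 1.3 The largest gaps

**Assumptions.**

- The potential $V:\mathbb R\to\mathbb R\cup\{+\infty\}$ is lower semicontinuous, and $V(x)/\log(1+x^2)\to\infty$ as $|x|\to\infty$.
- The equilibrium measure μ, which minimizes $\int V\,d\mu-\iint\log|x-y|\,d\mu\, d\mu$, has a density $\rho\in L^a$ for some $a>1$.
- The set $I$ is a finite union of nondegenerate compact intervals. On a neighbourhood of $I$, $V$ is $C^3$ and ρ is positive and Lipschitz.

We measure gaps in either of two ways. Each specifies a function $h$, an exponent $q$ and a measure ν on $I$.

**(U) Unfolded gaps.** Take $h=\rho$, $q=\infty$ and $\nu=\mu|_I$.

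**(R) Raw gaps.** Take $h\equiv\rho_I:=\min_I\rho$. Assume that the minimum is attained at finitely many points $u$, and that $\rho(x)-\rho_I\sim d_u|x-u|^{q_u}$ as $x\to u$ in $I$, with $d_u>0$ and $q_u\ge1$. Put $q=\max q_u$ and
$$\nu=\Gamma(1+1/q)\,\rho_I^{1+1/q}\sum_{u:\,q_u=q}n_u\,d_u^{-1/q}\,\delta_u,$$
where $n_u=1$ if $u\in\partial I$ and $n_u=2$ otherwise.

Define
$$c_\beta=C_\beta+\frac{\beta\kappa^2}4+\log\frac\pi2+\frac{1-\gamma}2\log\frac\beta2,\qquad 
R_N(t)=2\sqrt{\frac\ell\beta}-\kappa+\frac{\big(\frac{1+\gamma}2-\frac1q\big)\log(2\ell)+c_\beta+t}{\sqrt{\beta\ell}} .$$
The rescaled gaps $t_i$ are given by
$$\tfrac\pi2\,N\,h(\lambda_i)\,(\lambda_{i+1}-\lambda_i)=R_N(t_i).\tag{1.3}$$

**Theorem B.** *Let β > 0. In both cases (U) and (R), the point process $\Xi_N=\sum_{i<N:\,\lambda_i\in I}\delta_{(\lambda_i,t_i)}$ converges in law on $I\times(-\infty,+\infty]$ to the Poisson process with intensity $\nu(dx)\,e^{-t}dt$. In particular, the $k$-th largest rescaled gap $t_{(k)}$ satisfies*
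$$\mathbb P(t_{(k)}\le t)\longrightarrow e^{-m}\sum_{j<k}\frac{m^j}{j!},\qquad m=\nu(I)e^{-t}.\tag{1.4}$$
*The same holds for CβE on the whole circle, with $\frac N4(\theta_{i+1}-\theta_i)=R_N(t_i)$, $q=\infty$ and $\nu=d\theta/2\pi$.*

The proof shows that one may also require $\lambda_{i+1}\in I$. At β = 2, formula (1.4) then recovers the main theorems of [FW] and [Ch], including their constants.

A real symmetric *generalized Wigner matrix* has independent centred entries $H_{ij}$, $i\le j$. Their variances are comparable to $1/N$ and sum to 1 in each row, and every moment of $\sqrt N H_{ij}$ is uniformly bounded.

**Corollary C.** *For such a matrix, let $I=[a_1,a_2]\subset(-2,2)$ with $a_1<a_2$, and put $u=\max(|a_1|,|a_2|)$. Let $\mathfrak m_k$ be the $k$-th largest gap $\lambda_{i+1}-\lambda_i$ with $\lambda_i\in I$, and define $t_{(k)}$ by*
$$\frac N4\sqrt{4-u^2}\;\mathfrak m_k=2\sqrt{\ell}-1+\frac{-\frac9{16}\log(2\ell)+c_1+t_{(k)}}{\sqrt\ell},\qquad c_1=\tfrac14+\log\pi-\tfrac{61}{48}\log2+\tfrac32\zeta'(-1).$$
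*Then (1.4) holds with $\nu(I)=(4-u^2)^{3/2}/(2\pi u)$, doubled if $a_1=-a_2$.*

### 1.4 Method and conventions

Condition on a hole of half-length $r$, and treat its centre as one more integration variable. Four loop equations for the conditioned gas then involve only six statistics, and they determine the logarithmic derivative of the hole probability up to $O(r^{-2})$. This error is integrable.

On the circle we integrate up to a hole that fills the whole circle, where Selberg's integral gives the constant. This is the route taken at β = 2 in [DIKZ]. On the line we integrate down to a hole of fixed size, carrying along a weight that records all the other large gaps. Asymptotic independence of the large gaps then reduces to a law of large numbers for holes of fixed size.

The loop equations are used as in Johansson [Jo]. Testing a loop equation against a high power of its own leading term is an idea I take from Bourgade, Mody and Pain [BMP].

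We write $X=O_*(a)$ if $\|X\|_{L^n}\le C_na$ for every $n<\infty$. Such bounds multiply, by Hölder's inequality. Constants may depend on β, $V$ and $I$.

For a density proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_i e^{-\beta W(x_i)/2}$ and a field ψ, put
$$\mathcal L_\psi=\sum_{i,j}\psi[x_i,x_j]+\kappa\sum_i\psi'(x_i)-\sum_iW'(x_i)\psi(x_i),\qquad \nabla_\psi=\sum_i\psi(x_i)\partial_{x_i}.$$
Here $\psi[x,x']=(\psi(x)-\psi(x'))/(x-x')$ and $\psi[x,x]=\psi'(x)$. The substitution $x_i\mapsto x_i+\varepsilon\psi(x_i)$ multiplies the density, including the Jacobian, by $1+\varepsilon\frac\beta2\mathcal L_\psi+o(\varepsilon)$. If the substitution preserves the domain, then for bounded Lipschitz $F$,
$$\mathbb E[\mathcal L_\psi F]=-\tfrac2\beta\,\mathbb E[\nabla_\psi F].\tag{1.5}$$
Our fields are smooth on the domain and supported in a compact set on which $W$ is $C^3$. Dominated convergence therefore justifies (1.5) for every β > 0. Complex fields are allowed by linearity.

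## 2. Four equations for six random variables

Let $b\in[0,1]$ and $R\ge1$. Define the following polynomials in $X=(p,m_0,\dots,m_4)$:
$$\begin{aligned}
A_1&=2pm_0+2\kappa m_1,\\
A_2&=m_0^2-R^2+b\big[2pm_1-p^2+\kappa(3m_2-m_0)\big],\\
A_3&=2m_0m_1+2bpm_2+\kappa\big(4bm_3+2(1-b)m_1\big),\\
A_4&=2m_0m_2+m_1^2-R^2+b(2pm_3-p^2)+\kappa\big(5bm_4+3(1-b)m_2-m_0\big).
\end{aligned}$$

**Lemma 2.1.** *Let $X$ be a bounded random vector in $\mathbb R^6$ with $|m_k|\le m_0$ and $(1-b)|p|\le m_0$. Suppose that for $j=1,\dots,4$ and all polynomials $F$,*
$$\mathbb E[(A_j+e_j)F(X)]=-\tfrac2\beta\,\mathbb E[v_j\cdot\nabla F(X)],\tag{2.1}$$
*where the random variables $e_j$ and random vectors $v_j$ satisfy*
$$e_j=O_*(1),\quad |v_j|\le Cm_0,\quad e_2=O_*(b),\quad |v_2|\le Cbm_0,\quad v_1\cdot\nabla p=m_2-m_0+O_*(1).$$
*Then $p=O_*(1)$, $m_0=R+O_*(1)$, and*
$$-\tfrac\beta2\,\mathbb E\big[R^2+\kappa m_0+bp^2\big]=-\tfrac\beta2(R^2+\kappa R)+b\gamma+O(b/R).\tag{2.2}$$
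*The implied constants depend only on β and on the constants in the bounds for $e_j$ and $v_j$.*

*Proof.* Put $\xi=m_0+ip$ and $T=R+|\xi|$. Then $|\nabla A_j|\le CT$. Take $F=A_j^{n-1}$ with $n$ even. Hölder's inequality gives
$$\|A_j\|_n^2\le\|e_j\|_n\|A_j\|_n+C_n\|T\|_n^2,$$
with an extra factor $b$ in the last term when $j=2$. Hence
$$\|A_j\|_n\le C_n\|T\|_n,\qquad \|A_2\|_n\le C_n\sqrt b\,\|T\|_n.\tag{2.3}$$

We have $2|p|m_0\le|A_1|+Cm_0$. Also
$$m_0^2-p^2-R^2=A_2-2bpm_1-(1-b)p^2+O(m_0),\qquad |2bpm_1|+(1-b)p^2\le3|p|m_0 .$$
Therefore
$$|\xi^2-R^2|\le C(|A_1|+|A_2|+T).\tag{2.4}$$
By (2.3) and (2.4), $\|T\|_n^2\le\|T^2\|_n\le CR^2+C_n\|T\|_n$. So $T=O_*(R)$ and $A_j=O_*(R)$. Since $\operatorname{Re}\xi\ge0$, we have $|\xi+R|\ge R$, and (2.4) gives $\xi-R=O_*(1)$.

The formula for $A_3$ now gives $2Rm_1=O_*(R)$. The formula for $A_4$ then gives $2Rm_2-R^2=O_*(R)$. Thus
$$p,\quad m_0-R,\quad m_1,\quad m_2-R/2\qquad\text{are all }O_*(1).$$
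In particular, the square bracket in $A_2$ equals $\kappa R/2+O_*(1)$. By (2.3), $m_0^2-R^2=O_*(\sqrt b\,R)$, so $m_0-R=O_*(\sqrt b)$.

Finally, apply (2.1) with $j=2$, $F=1$, and with $j=1$, $F=p$:
$$2R\,\mathbb E[m_0-R]+b\kappa R/2=O(b),\qquad 2R\,\mathbb E[p^2]=R/\beta+O(1).$$
So $\mathbb Em_0=R-b\kappa/4+O(b/R)$ and $\mathbb Ep^2=\frac1{2\beta}+O(1/R)$. Since $\beta\kappa^2/8-1/4=\gamma$, this proves (2.2). ∎

## 3. Proof of Theorem A

### The conditioned ensemble

Put
$$\epsilon=\tan\tfrac\alpha2,\qquad b=1-\sigma^2,\qquad R=N\sigma,\qquad M=N+\kappa,\qquad w(u)=bu^2+1-b .$$
The substitution $u_i=\epsilon\cot(\theta_i/2)$ gives
$$\mathsf P_N(\alpha)=\frac{2^{\beta N(N-1)/2}}{\pi^NZ_N}\int_{[-1,1]^N}\prod_{i<j}|u_i-u_j|^\beta\prod_i\Big(\epsilon+\frac{u_i^2}\epsilon\Big)^{-\beta M/2}du.\tag{3.1}$$
In this section, $\mathbb E$ refers to the normalized integrand, for which $W=M\log w$. Let
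$$p_k=\sum_i u_i^k,\qquad p=p_1,\qquad m_k=\sum_i w(u_i)u_i^k=bp_{k+2}+(1-b)p_k .$$
Then $|m_k|\le m_0$ and $(1-b)|p|\le(1-b)N\le m_0$.

Set $B_k=\mathcal L_{wu^k}$. Using $W'w=2Mbu$ and $M=N+\kappa$, we find
$$B_k=b\sum_{j=1}^kp_jp_{k+1-j}+(1-b)\sum_{j=0}^{k-1}p_jp_{k-1-j}+\kappa k\,m_{k-1}.$$
In particular $B_0=0$ and $B_1=R^2+\kappa m_0+bp^2$. Expanding gives the following identities.

| field ψ | $\mathcal L_\psi$ |
|---|---|
| $w\,(u^2-1)$ | $B_2=A_1$ |
| $bw\,(u^3-u)$ | $b(B_3-B_1)=A_2$ |
| $w\,(wu^2-1)$ | $bB_4+(1-b)B_2=A_3$ |
| $w\,(wu^3-u)$ | $bB_5+(1-b)B_3-B_1=A_4$ |

All four fields vanish at $\pm1$. They are bounded in absolute value by $2w$, and the second by $bw$. So (1.5) gives the hypotheses of Lemma 2.1, with $e_j=0$ and $v_j=\nabla_\psi X$.

### The differential identity

One more field is needed. The identity $b^2u^2(u^2-1)/w=bu^2-1+\sigma^2/w$ gives
$$\mathcal L_{b(u^3-u)}=B_1-M\sum_i\frac{\epsilon^2-u_i^2}{\epsilon^2+u_i^2}.$$
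This has mean zero by (1.5). Differentiating (3.1) therefore yields $\epsilon\,\partial_\epsilon\log\mathsf P_N=-\frac\beta2\mathbb EB_1$. Since $\epsilon\partial_\epsilon=b\sigma\partial_\sigma$, (2.2) shows that for $N\sigma\ge1$,
$$\partial_\sigma\log\mathsf P_N=-\frac\beta2\,\frac{N^2\sigma+\kappa N}{1-\sigma^2}+\frac\gamma\sigma+O\Big(\frac1{N\sigma^2}\Big).$$
Let $\mathcal R_N(\sigma)$ be $\log \mathsf P_N$ minus the first three terms on the right of (1.2). Integrating,
$$\mathcal R_N(\sigma)=\mathcal R_N(1-)+O(1/(N\sigma)).$$

### The constant

As $\sigma\to1$, we have $\epsilon\to\infty$, $\cos(\alpha/2)\sim1/\epsilon$ and $\operatorname{artanh}\sigma=\log(2\epsilon)+o(1)$. So (3.1) gives
$$\mathcal R_N(1-)=\big(2\tau N^2+(2-3\tau)N\big)\log2-N\log\pi-\gamma\log N+\log(\mathcal S_N/Z_N),\tag{3.2}$$
where $\mathcal S_N=\int_{[0,1]^N}\prod_{i<j}|u_i-u_j|^{2\tau}du$. By Selberg's formula,
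$$\frac{\mathcal S_N}{Z_N}=\prod_{j=0}^{N-1}\Gamma(1+j\tau)^3\Big/\prod_{j=N}^{2N-1}\Gamma(2-\tau+j\tau).$$

Let $G(n)=\sum_{j=1}^{n-1}\log\Gamma(1+j\tau)$. Insert the definition of ϖ. Then use Stirling's formula, the expansion of the harmonic sum, and
$$\sum_{j=1}^{n-1}j\log j=\Big(\frac{n^2-n}2+\frac1{12}\Big)\log n-\frac{n^2}4+\frac1{12}-\zeta'(-1)+O(1/n).$$
The result is
$$G(n)=\frac{\tau n^2}2\Big(\log(\tau n)-\frac32\Big)+\frac{1-\tau}2n\big(\log(\tau n)-1\big)+\frac n2\log2\pi+\frac\gamma3\log n+\Theta+O(1/n).$$

Next,
$$\log\Gamma(2-\tau+x)-\log\Gamma(1+x)=(1-\tau)\log x+\frac{(1-\tau)(2-\tau)}{2x}+O(x^{-2}).$$
So the logarithm of the denominator in Selberg's formula equals
$$G(2N)-G(N)+(1-\tau)N\big(\log(4\tau N)-1\big)+\frac{(1-\tau)^2}\tau\log2+O(1/N).$$
Subtracting this from $3G(N)$ gives
$$\log\frac{\mathcal S_N}{Z_N}=-\big(2\tau N^2+3(1-\tau)N\big)\log2+N\log2\pi+\gamma\log N+3\Theta-\Big(\frac\gamma3+\frac{(1-\tau)^2}\tau\Big)\log2+O(1/N).$$
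By (3.2), $\mathcal R_N(1-)=C_\beta+O(1/N)$. This proves (1.2). Taking $\alpha=\pi s/N$ and $N\to\infty$ gives the statement about $\mathsf P(s)$. ∎

## 4. A local law

From now on $N$ is large, and we treat two models together. The first is (1.1). The second is CβE in the coordinate $\lambda=\tan(\theta/2)$. Its density is (1.1) with $NV$ replaced by $(N+\kappa)V$, where $V=\log(1+x^2)$. In that case μ is the Cauchy law and $I$ is any compact interval. In both models, $V-2\int\log|\cdot-y|\,d\mu(y)$ is constant near $I$.

Let $\mu_N$ be the empirical measure, and put $d_N=\sup_x|(\mu_N-\mu)((-\infty,x])|$. The next bound is of a standard type; compare [MM].

**Lemma 4.1.** *There is $c>0$ such that $\mathbb P(d_N>N^{-c})\le e^{-N}$.*

*Proof.* Consider (1.1) first. By the Euler–Lagrange conditions [ST], for a suitable constant the function $U=V/2-\int\log|\cdot-y|\,d\mu(y)-\text{const}$ is nonnegative almost everywhere and vanishes μ-almost everywhere. Put $\xi=N(\mu_N-\mu)$. The density of the unordered points is proportional to
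$$\exp\Big(\frac\beta2\mathcal I-\beta N\sum_i U(\lambda_i)\Big),\qquad \mathcal I=\iint_{x\ne y}\log|x-y|\,d\xi\, d\xi .$$
Jensen's inequality with respect to $\mu^{\otimes N}$ bounds the normalizing integral below by $e^{-CN}$. Also $\int e^{-\beta NU}\le C$. Hence $\mathcal I\ge-CN$ outside an event of probability $e^{-N}$.

Let $a'=a/(a-1)$ and $\eta=N^{-a'}$. The function $\log|x+i\eta|-\log|x|$ is nonnegative and has $L^{a'}$ norm $O(1/N)$. Therefore
$$\mathcal I\le\iint\log|x-y+i\eta|\,d\xi\, d\xi+CN\ell=-\int_0^\infty e^{-\eta t}|\hat\xi(t)|^2\frac{dt}t+CN\ell .$$
Using $|\hat\xi|\le2N$ for $|t|>N$, we get $\int|\hat\xi(t)|^2(1+t^2)^{-1}dt\le CN\ell$. So $|\xi(f)|\le C\sqrt{N\ell}\,\|f\|_{H^1}$.

Apply this to trapezoidal functions with ramps of width $N^{-1/2}$. By Hölder's inequality, each ramp has μ-mass $O(N^{-1/(2a')})$. This bounds $\mu_N-\mu$ on all subintervals of a fixed compact interval containing the support of μ, and hence bounds $d_N$.

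On the circle, use $|1-e^{i\theta}|^2\le e^{1/N}|1-e^{i\theta-1/N}|^2$. It gives
$$\sum_{j\ne k}\log|e^{i\theta_j}-e^{i\theta_k}|\le CN\ell-\sum_{n\ge1}\frac{e^{-n/N}}n\Big|\sum_je^{in\theta_j}\Big|^2 .$$
Since $Z_N\ge1$, the last sum is $O(N\ell)$ outside an event of probability $e^{-N}$. The Erdős–Turán inequality then gives $d_N\le C\ell/\sqrt N$. ∎

Fix a small compact neighbourhood $I'$ of $I$. Fix a smooth cutoff $0\le\chi\le1$ that equals 1 near $I'$ and has compact support in the neighbourhood where our assumptions hold. For $E\in I'$, use the coordinates
$$x_i=N\rho(E)(\lambda_i-E),\qquad S(z)=\sum_i\frac1{z-x_i}-\frac{V'(E)}{2\rho(E)} .$$
We regard χ also as a function of $x$, so that $\chi=1$ for $|x|\le cN$. The quantities $W$, $\mathcal L_\psi$ and $\nabla_\psi$ refer to these coordinates. All estimates below are uniform in $E\in I'$.

**Lemma 4.2.** *For $\psi(x)=\chi(x)/(z-x)$ and $|z|\le N^{1/4}$,*
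$$\mathcal L_\psi=S(z)^2-\kappa S'(z)+\pi^2+\mathcal E(z),\tag{4.1}$$
*where $\mathcal E$ is holomorphic away from the particles. If $\min_i|z-x_i|\ge\frac12$, then*
$$|\mathcal E(z)|\le C(1+|z|)(d_N+N^{-1/2}).$$

*Proof.* Put $\hat z=E+z/(N\rho(E))$, and in the variable λ define
$$\phi=\frac{\chi}{\hat z-\lambda},\qquad f=\frac{1-\chi}{\hat z-\lambda},\qquad k=(\chi V')[\lambda,E].$$
For any probability measure $m$, we have the algebraic identity
$$\iint\phi[\lambda,\lambda']\,dm\,dm-\int V'\phi\,dm=\Big(\int\frac{dm}{\hat z-\lambda}-\frac{V'(E)}2\Big)^2+J_{\hat z}(m)+(\hat z-E)\int\frac{k\,dm}{\lambda-\hat z},$$
where
$$J_{\hat z}(m)=\int k\,dm-\iint f[\lambda,\lambda']\,dm\,dm-\tfrac14V'(E)^2 .$$
For $m=\mu$, the left side vanishes by the Euler–Lagrange equation. Letting $\hat z\to E$ vertically gives $J_E(\mu)=\pi^2\rho(E)^2$.

For any function $F$, the total variation of $\lambda\mapsto F[\lambda,\lambda']$ is at most $\|F''\|_{L^1}$. Hence $J_{\hat z}(\mu_N)=J_E(\mu)+O(d_N+|z|/N)$.

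Now take $m=\mu_N$ and divide by $\rho(E)^2$. Adding the terms of $\mathcal L_\psi$ that contain κ gives (4.1), with
$$|\mathcal E(z)|\le Cd_N+C\,\frac{1+|z|}N\Big(1+\sum_i|x_i-z|^{-1}\Big).$$
At most $C(Nd_N+\sqrt N)$ particles have $|x_i|\le\sqrt N$. Each of the others contributes $O(N^{-1/2})$ to the sum. ∎

**Lemma 4.3.** *Let $\eta\ge1$, and let $\varrho\in\mathbb C$ satisfy $c\le\operatorname{Re}\varrho\le|\varrho|\le C$. Let $S$ be a bounded random variable with $\operatorname{Im}S\le0$. Suppose that for every polynomial $F$ in $S,\bar S$,*
$$\mathbb E[(S^2+\varrho^2+e)F]=\mathbb E[v\,\partial F+v'\,\bar\partial F],$$
*where $|e|\le C|S|/\eta+O_*(1/\eta)$ and $|v|+|v'|\le C|S|/\eta^2$. Then $S=-i\varrho+O_*(1/\eta)$.*

*Proof.* Put $P=S^2+\varrho^2$ and take $F=P^{n-1}\bar P^n$. With norms in $L^{2n}$ and $A=(1+\|S\|)/\eta$, Hölder's inequality gives $\|P\|^2\le C_n(A\|P\|+A^2)$. So $\|P\|\le C_nA$. Since $\|S\|^2\le C+\|P\|$, it follows that $\|S\|\le C_n$ and $P=O_*(1/\eta)$. Finally, $|S-i\varrho|\ge\operatorname{Re}\varrho$. ∎

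Set $L=\ell^{10}$. For $\operatorname{Im}z=\eta>0$,
$$|S'(z)|\le\sum_i|z-x_i|^{-2}=|\operatorname{Im}S(z)|/\eta .\tag{4.2}$$
The field of Lemma 4.2 is bounded by $1/\eta$. So (1.5), (4.2) and Lemmas 4.1–4.3 give
$$S(z)=-i\pi+O_*(1/\operatorname{Im}z)\qquad(|z|\le3L,\ \operatorname{Im}z\ge1).\tag{4.3}$$

Let $\mathcal N(J)$ be the number of $x_i$ in $J$. For fixed $K\ge2$ and any deterministic interval $J\subset[-2L,2L]$ of length at most $K^2$,
$$\mathcal N(J)=|J|+O_*(\log K).\tag{4.4}$$
To see this, integrate $S$ around the rectangle $J\times[-K^2,K^2]$. By (4.3), the horizontal sides give $2\pi i|J|+O_*(1)$. A vertical side at $t$ gives $\pm2i\int_0^{K^2}\operatorname{Re}S(t+i\eta)\,d\eta$. The range $\eta\ge1$ contributes $O_*(\log K)$. The range $\eta\le1$ contributes $O(|S(t+i)|)$, because
$$\int_0^1\Big|\frac x{x^2+\eta^2}-\frac x{x^2+1}\Big|\,d\eta\le\frac{\pi/2}{x^2+1}.$$

## 5. Holes of fixed size

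Let ω be the probability density proportional to $\exp\big(-1/(1-y^2/L^2)\big)$ on $(-L,L)$. Define
$$H_r=\int\omega(y)\,\mathbf 1\{\mathcal N((y-r,y+r))=0\}\,dy .$$

**Proposition 5.1.** *For fixed $r>0$, $\mathbb E|H_r-\mathsf P(2r)|\to0$, uniformly in $E\in I'$.*

We compare the conditional law in a box with CβE, and use convexity in the gaps. For related uses of this convexity, see [BEY, EHL, Jn]. We need one external fact, which follows from [CMN]: with probability tending to 1, every arc contains its expected number of points of the $M$-point CβE up to an error $O(\log M)$.

*Proof.* Put $s=2r$. Let $K$ be a large constant and $D=K^{1/10}$. We let $N\to\infty$ first, and then $K\to\infty$.

Let $Y(t)$ be the fraction of $y\in[t,t+K]$ for which $(y-r,y+r)$ is empty. Then $H_r=\int\omega(t)Y(t)\,dt+O(K/L)$. It suffices to show that $Y(t)\to\mathsf P(s)$ in probability when $t$ is sampled independently from ω. Translate coordinates so that $t=0$, and put $J=[0,K]$.

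*Step 1: a good event.* With probability tending to 1, the following hold.

- (a) $\big|\mathcal N(J')-|J'|\big|\le D$ for all intervals $J'\subset[-K^2,K^2]$.
- (b) $|S(iK)+i\pi|\le D/K$ and $|S(iK^2)|\le4$.
- (c) No particle lies within $1/D$ of $\partial J$.

Property (a) follows from (4.4) and a union bound over integer endpoints, and (b) follows from (4.3). Property (c) fails with probability $O(1/D)$, because $\omega\le C/L$ and the expected number of particles per unit length is bounded.

Write $\delta(x)=\operatorname{dist}(x,\partial J)$. The exterior force at $x\in J$ is
$$f(x)=\sum_{x_j\notin J}\frac1{x-x_j}-\frac{W'(x)}2=S(iK)+\sum_jk_x(x_j)+O(L/N),\qquad k_x(v)=\frac{\mathbf 1_{v\notin J}}{x-v}-\frac1{iK-v}.$$
The function $k_x$ has total variation $O(1/\delta(x))$ and integral $\log\frac{K-x}x+i\pi$. For $|v|\ge K^2$ it is $O(K/v^2)$, so by (b) and (4.2) the particles there contribute $O(1/K)$. Thus (a) and (b) imply
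$$f(x)=\log\frac{K-x}x+O\big(D/\delta(x)\big)\quad\text{for all }x\in(0,K),\qquad |M-K|\le D,\tag{5.1}$$
where $M=\mathcal N(J)$. By (a) and (c), the relabelled interior particles lie in the convex set
$$\Omega=\{1/D\le x_1<\dots<x_M\le K-1/D:\ |x_i-i|\le D\text{ for all } i\}.$$

*Step 2: comparison with CβE.* Condition on an exterior configuration that satisfies (5.1). Let $\mathbb Q$ be the conditional law of the interior particles. Let $\mathbb Q_0$ be the $M$-point CβE on $\mathbb R/K\mathbb Z$, represented in $J$. By [CMN] and rotation invariance, $\mathbb Q_0(\Omega)\ge\frac12$ for large $K$.

The partial fraction expansion of the cotangent gives
$$\partial_{x_i}\log\frac{d\mathbb Q}{d\mathbb Q_0}=\beta\big(f(x_i)-f_0(x_i)\big),\qquad f_0(x)=\sum_{j=1}^M\sum_{n\ne0}\frac1{x-x_j-nK},$$
with symmetric summation in $n$. On Ω, the periodic extension of the configuration has discrepancy $O(D)$ from the constant density $M/K$. Summation by parts shows that $f_0$ also satisfies the estimate in (5.1).

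On Ω we have $\sum_i1/\delta(x_i)\le C(D^2+\log K)$, and each coordinate varies by at most $2D$. So $\log(d\mathbb Q/d\mathbb Q_0)$ oscillates by at most $CD^4$ on Ω. Hence, for every event $\mathcal B$,
$$\mathbb Q(\mathcal B\cap\Omega)\le2e^{CK^{2/5}}\,\mathbb Q_0(\mathcal B).\tag{5.2}$$

*Step 3: concentration.* Let $g_i=x_{i+1}-x_i$ and $Z=K^{-1}\sum_{i<M}\min(g_i,s)$. Then $Y=1-Z+O(1/K)$, and the same holds for the empty fraction on the circle. Thus
$$\mathbb E_{\mathbb Q_0}[1-Z]=\mathsf P_M(\pi s/K)+O(1/K)\longrightarrow\mathsf P(s).$$

For two ordered configurations $x,x'$, put $\delta_i=(g_i-g_i')/(g_i+g_i')$. Both $-\log\sin(\pi v/K)$ and $\log v-\log\sin(\pi v/K)$ are convex on $(0,K)$. Also $\log\frac{g_i+g_i'}{2\sqrt{g_ig_i'}}\ge\delta_i^2/2$. So the density $\pi_0$ of $\mathbb Q_0$ satisfies
$$\pi_0\Big(\frac{x+x'}2\Big)\ge\sqrt{\pi_0(x)\pi_0(x')}\;\exp\Big(\frac\beta2\sum_i\delta_i^2\Big).$$
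Moreover,
$$|Z(x)-Z(x')|\le\frac{2s}K\sum_i|\delta_i|\le CK^{-1/2}\Big(\sum_i\delta_i^2\Big)^{1/2}.$$
The Prékopa–Leindler inequality, used as in [Ma], now gives for all $z$ and all $\varepsilon>0$
$$\mathbb Q_0(Z\le z)\,\mathbb Q_0(Z\ge z+\varepsilon)\le e^{-c\varepsilon^2K}.$$
So $Z$ concentrates around its median, which differs from its mean by $o(1)$. For large $K$ we conclude that
$$\mathbb Q_0\big(|1-Z-\mathsf P(s)|>2\varepsilon\big)\le4e^{-c\varepsilon^2K}.$$
Together with (5.2) and Step 1, this proves the proposition. ∎

## 6. Large holes

Let $1\le r\le\ell$ and $|y|\le L$. Outside the hole $(y-r,y+r)$, define
$$u=\frac r{x-y}\in[-1,1],\qquad \psi_k(x)=-r\chi(x)u^k\quad(1\le k\le5).$$
Call a symmetric Lipschitz function $\Phi(x_1,\dots,x_N)$ *admissible* if $0\le\Phi\le1$ and $|\nabla_{\psi_k}\Phi|\le1/\ell$ almost everywhere on the event that the hole is empty, for all such $k,y,r$.

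Let $H_r^\sharp$ be defined like $H_r$, with one more requirement inside the indicator: $[-5L,5L]$ contains an empty open interval of length $r$ that is disjoint from $(y-r,y+r)$.

**Proposition 6.1.** *Uniformly in $E\in I'$, $\ell^{1/4}\le r\le\ell$ and admissible Φ,*
$$\mathbb E[H_r\Phi]=\big(\mathbb E\Phi+o(1)\big)\,\mathsf G(\pi r),\tag{6.1}$$
$$\mathbb E[H_r^\sharp]=o(1)\,\mathsf G(\pi r).\tag{6.2}$$

*Proof.* By linearity, it suffices to prove (6.1) for the weights 1 and $1+\Phi$. So we assume instead that $1\le\Phi\le2$.

Put $Q(r)=\mathbb E[H_r\Phi]$. Let $\mathbb P_r$ be the following joint law of the configuration and the centre $y$:
$$Q(r)^{-1}\,\omega(y)\,\Phi\,\mathbf 1\{\mathcal N((y-r,y+r))=0\}\;dy\,d\mathbb P .$$

*Step 1: loop equations with a moving hole.* Suppose that a field ψ, which may depend on $y$, satisfies $\psi(y\pm r)=\dot y\pm\dot r$ for constants $\dot y,\dot r$. The map
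$$(x_i,y)\mapsto(x_i+\varepsilon\psi(x_i),\,y+\varepsilon\dot y)$$
sends the hole event for $r$ onto the hole event for $r+\varepsilon\dot r$. Its Jacobian matrix is triangular. Put
$$e_\psi=\frac2\beta\Big(\dot y\,\frac{\omega'(y)}{\omega(y)}+\frac{\nabla_\psi\Phi}\Phi\Big).$$
If $\dot r=0$, we obtain as in (1.5)
$$\mathbb E_r[(\mathcal L_\psi+e_\psi)F]=-\tfrac2\beta\,\mathbb E_r[(\nabla_\psi+\dot y\,\partial_y)F].\tag{6.3}$$
For $\psi_k$ we have $(\dot y,\dot r)=(-r,0)$ when $k$ is even, and $(\dot y,\dot r)=(0,-r)$ when $k$ is odd. Taking $\psi=\psi_1$ shows that $Q$ is differentiable, with
$$r\,\partial_r\log Q=-\tfrac\beta2\,\mathbb E_r[\mathcal L_{\psi_1}]+O(1/\ell).\tag{6.4}$$

Assume for now that $Q(r)\ge e^{-\ell^3}$, and let $O_*$ refer to $\mathbb P_r$. Lemma 4.1 gives $d_N=O_*(N^{-c})$. Also
$$\mathbb P_r\big((1-y^2/L^2)^{-1}>A\big)\le Ce^{\ell^3-A}\qquad(A\ge1).$$
Hence $\omega'/\omega=O_*(\ell^6/L)=O_*(\ell^{-4})$.

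*Step 2: the differential identity.* Put
$$R=\pi r,\qquad p=p_1=-rS(y),\qquad p_j=\sum_iu_i^j\ \ (j\ge2),\qquad m_k=p_{k+2}.$$
Near $z=y$ we have $S(z)=-\sum_{j\ge1}p_jr^{-j}(z-y)^{j-1}$. The field $\psi_k$ is $r^{k+1}$ times the coefficient of $(z-y)^{k-1}$ in $\chi(x)/(z-x)$. Take that coefficient in (4.1), and use Cauchy's estimate on $|z-y|=\frac12$ for the error. After decreasing $c$,
$$\mathcal L_{\psi_k}=\sum_{j=1}^kp_jp_{k+1-j}+\kappa k\,p_{k+1}+R^2\mathbf 1_{k=1}+O_*(N^{-c}).\tag{6.5}$$

The four fields
$$\psi_2,\qquad\psi_3-\psi_1,\qquad\psi_4,\qquad\psi_5-\psi_1$$
have $\dot r=0$. By (6.5), their observables $\mathcal L_\psi$ are $A_1,\dots,A_4$ with $b=1$, up to $O_*(N^{-c})$. For each of them, $e_\psi=O_*(1)$.

Next, $p$ differs from $\sum_iu_i$ by a constant, and
$$\nabla_{\psi_k}u_i=\chi(x_i)u_i^{k+2},\qquad -r\,\partial_yu_i=-u_i^2 .$$
So the four vectors $v_j=(\nabla_\psi+\dot y\,\partial_y)X$ are $O(m_0)$, and
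$$v_1\cdot\nabla p=\sum_i\big(\chi(x_i)u_i^4-u_i^2\big)=m_2-m_0+O(1).$$
Lemma 2.1 therefore applies. Combining (2.2), (6.4) and (6.5), and using $r\le\ell$, we get
$$\partial_r\log\frac{Q(r)}{\mathsf G(\pi r)}=O(r^{-2})\qquad\text{whenever }1\le r\le\ell\text{ and }Q(r)\ge e^{-\ell^3}.\tag{6.6}$$

*Step 3: integration.* Fix a large $r_0$. By Proposition 5.1 and Theorem A, for large $N$,
$$Q(r_0)=\mathsf G(\pi r_0)\,\mathbb E\Phi\;e^{O(1/r_0)} .$$
By (6.6), the estimate $Q(r)=\mathsf G(\pi r)\,\mathbb E\Phi\,e^{O(1/r_0)}$ persists for $r\in[r_0,\ell]$ until $Q$ first reaches $e^{-\ell^3}$. But this estimate gives $Q(r)\ge e^{-C\ell^2}$, so by continuity that level is never reached. Since $r_0$ is arbitrary, (6.1) follows.

*Step 4: no second hole nearby.* Take $\Phi=1$ and $\ell^{1/4}\le r\le\ell$. Let $w=t+i\eta$, where $t$ is an integer with $\frac32r\le|t|\le7L$ and $\eta\in\{\sqrt r,2\sqrt r\}$. Put $A=r^2/(w^2-r^2)$, so that $|A|\le\frac45$. The field
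$$\psi(x)=\frac{\chi(x)}{y+w-x}+Ar^{-2}\psi_1(x)$$
is $O(1/\eta)$. It takes the same value $\dot y=w/(w^2-r^2)=O(1/r)$ at both points $y\pm r$, so (6.3) applies.

By Lemma 2.1 and (6.5), $r^{-2}\mathcal L_{\psi_1}=\pi^2+O_*(1/r)$. Hence, with $S=S(y+w)$ and $\varrho(w)=\pi\sqrt{1+A}$,
$$\mathcal L_\psi+e_\psi=S^2+\varrho(w)^2-\kappa S'+O_*(1/r).$$
By (4.2), the operator $\nabla_\psi+\dot y\,\partial_y$ applied to $S$ or $\bar S$ gives $O(|S|/\eta^2)$. Lemma 4.3 yields
$$S(y+w)=-i\varrho(w)+O_*(r^{-1/2}).$$

For given $t$, the two values of $\varrho(w)$ differ by $O(r^{-1/2})$. There are $O(L)=O(r^{40})$ values of $t$. So, with $\mathbb P_r$-probability $1-o(1)$,
$$\frac{\operatorname{Im}S(y+t+2i\sqrt r)}{\operatorname{Im}S(y+t+i\sqrt r)}\le\frac32\qquad\text{for all these }t .$$
Suppose that a second empty interval exists, as in the definition of $H_r^\sharp$. Then one of the points $y+t$ is at distance at least $r/2-1$ from every particle. At that point the ratio equals $2-O(1/r)$, by termwise comparison. This proves (6.2). ∎

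## 7. Proof of Theorem B and Corollary C

We pass from holes to gaps through the functions $(t_i-t)_+$, as in [FW]. We then verify an asymptotic form of Mecke's equation for the Poisson process. Write $\Pi=\nu\otimes e^{-t}dt$.

### Step 1: the intensity

For fixed $t$, put
$$r(E,t)=\frac{\rho(E)R_N(t)}{\pi h(E)}\asymp\sqrt\ell,\qquad a_N(E)=\frac\pi2\sqrt{\beta\ell}\,Nh(E),\qquad f_N(E,t)=a_N(E)\,\mathsf G\big(\pi r(E,t)\big).$$
The definitions of $R_N$ and $c_\beta$ give
$$\tfrac\pi2\sqrt{\beta\ell}\,N\,\mathsf G(R_N(t))=(1+o(1))(2\ell)^{1/q}e^{-t}.$$
So with $\delta=\rho(E)/h(E)-1$, uniformly on $I'$,
$$f_N(E,t)=(1+o(1))\,e^{-t}h(E)(2\ell)^{1/q}\exp\big(-(1+o(1))\,\ell\,(2\delta+\delta^2)\big).$$
In case (U), $\delta=0$. In case (R), apply Laplace's method at each minimizer, using
$$\int_0^\infty e^{-2\ell d_ux^{q_u}/\rho_I}\,dx=\Gamma(1+1/q_u)\Big(\frac{\rho_I}{2\ell d_u}\Big)^{1/q_u}.$$
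In both cases,
$$f_N(E,t)\mathbf 1_I(E)\,dE\to e^{-t}\nu\ \text{ weakly},\qquad f_N(E,t)\le C_t\,\ell\ \text{ if }\operatorname{dist}(E,I)\le2\ell^{-2}.\tag{7.1}$$

### Step 2: from holes to gaps

If $(-2\ell,2\ell)$ is empty, then $H_\ell\ge c\ell/L$. By (6.1), this has probability at most $e^{-c\ell^2}$. Take a union bound over a $1/N$-net of values of $E$. Outside an event of probability $e^{-c'\ell^2}$, every interval of length $C\ell/N$ centred in $I'$ contains some $\lambda_i$.

From now on, expectations are restricted to this good event. Since $a_NH_r\le CN\ell$, the restriction changes our uses of Proposition 6.1 by $o(1)$.

For $E$ within $\ell^{-1}$ of $I$ and $r=r(E,t)$, we have $H_r=\sum_iH^{(i)}$, where
$$H^{(i)}(E,t)=\int\omega(y)\,\mathbf 1\{x_i+r\le y\le x_{i+1}-r\}\,dy .$$
This vanishes unless $|E-\lambda_i|\le CL/N$. In that range, (1.3) gives
$$a_N(E)\,(x_{i+1}-x_i-2r)=N\rho(E)\big(t_i-t+O(\ell^2L/N)\big).$$
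In particular, $H^{(i)}=0$ if $t_i<t-1$. Moreover $t_i\le C\ell^{3/2}$, the density ω varies by $O(\ell/L^2)$ across the gap, and $\int N\rho(E)\,\omega(x_i)\,dE=1+O(L/N)$. Hence, uniformly for $\lambda_i$ within $\ell^{-2}$ of $I$,
$$\int a_N(E)\,H^{(i)}(E,t)\,dE=(t_i-t)_++o(1)\,\mathbf 1\{t_i\ge t-1\}.\tag{7.2}$$

Let $B$ be a set within distance $\ell^{-2}$ of $I$, and let $B^+$ be its $\ell^{-2}$-neighbourhood. By (7.2), and (6.1) with $\Phi=1$,
$$\mathbb E\sum_{\lambda_i\in B}(t_i-t)\,\mathbf 1\{t_i\ge t+1\}\le3\int_{B^+}f_N(E,t)\,dE .\tag{7.3}$$
By (7.1), this has two consequences.

1. For $B=I$, the right side tends to $3\nu(I)e^{-t}$. So the expected number of points above any level is bounded, and no mass escapes to $t=+\infty$.
2. If $B$ is a bounded number of intervals of length $O(\ell^{-2})$, the right side is $O(1/\ell)$. In particular, large gaps within $\ell^{-2}$ of $\partial I$ are negligible. This also shows that we may require $\lambda_{i+1}\in I$.

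### Step 3: an admissible weight

Let $g\ge0$ be Lipschitz and compactly supported on $I\times\mathbb R$. Put
$$g_N(\lambda,t)=g(\lambda,t)\min\{1,\ell^2\operatorname{dist}(\lambda,I^c)\},$$
extended by zero for $\lambda\notin I$. Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to 0 on $[-3,3]$ and to 1 outside $[-4,4]$. For $E\in I$, define
$$\Phi_E=\exp\Big(-\sum_j\vartheta(x_j/L)\,g_N(\lambda_j,t_j)\Big),\qquad \Psi_i=\exp\Big(-\sum_{j\ne i}g_N(\lambda_j,t_j)\Big).$$

We check that $\Phi_E$ is admissible. The gaps that contribute to its gradient are disjoint, have length comparable to $\sqrt\ell$, and lie in $\{|x|\ge2L,\ \chi=1\}$. On that set, $|\psi_k|\le r^2/L$ and $|\psi_k'|\le Cr^2/x^2$. Summing over these gaps, for every $1\le r\le\ell$,
$$|\nabla_{\psi_k}\Phi_E|\le C\sum_j\bigg[\Big(\frac{\mathbf 1\{|x_j|\le4L\}}L+\frac{\ell^2}N\Big)\frac{r^2}L+\sqrt\ell\int_{x_j}^{x_{j+1}}\frac{r^2}{x^2}\,dx\bigg]\le\frac{C\ell^4}L\le\frac1\ell .$$

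By the second consequence of (7.3), applied to a neighbourhood of $E$,
$$\mathbb E\Phi_E=\mathbb Ee^{-\Xi_N(g_N)}+o(1)\qquad\text{uniformly in }E\in I.$$

Now let $r=r(E,t)$, and suppose that the hole $(y-r,y+r)$ lies in gap $i$. Then $\vartheta(x_i/L)=0$. So $\Phi_E=\Psi_i$ unless some other gap $j$ has $|x_j|\le4L$ and $g_N(\lambda_j,t_j)>0$. Such a gap has length $(2+o(1))r$. Hence
$$\sum_iH^{(i)}\,|\Phi_E-\Psi_i|\le H_r^\sharp .$$
Proposition 6.1 now gives, uniformly in $E\in I$,
$$a_N(E)\,\mathbb E\sum_iH^{(i)}(E,t)\,\Psi_i=\big(\mathbb Ee^{-\Xi_N(g_N)}+o(1)\big)f_N(E,t)+o(1).\tag{7.4}$$

### Step 4: the Poisson limit

Integrate (7.4) against $\varphi\in C(I)$. Use (7.1) on the right and (7.2) on the left, and control the errors by (7.3) with $t-2$ in place of $t$. We obtain
$$\mathbb E\sum_{\lambda_i\in I}F(\lambda_i,t_i)\,\Psi_i=\Pi(F)\,\mathbb Ee^{-\Xi_N(g_N)}+o(1)\tag{7.5}$$
for $F(\lambda,t')=\varphi(\lambda)(t'-t)_+$. Here we used $\int(t'-t)_+e^{-t'}dt'=e^{-t}$.

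Every compactly supported, continuous, piecewise linear function of $t'$ is a linear combination of functions $(t'-t)_+$. By uniform approximation and (7.3), identity (7.5) therefore holds for all $F\in C_c(I\times\mathbb R)$.

For $z\in[0,1]$, let $\Lambda_N(z)=\mathbb Ee^{-z\Xi_N(g_N)}$. Apply (7.5) with $zg$ in place of $g$ and with $F=ge^{-zg}$. This $F$ differs from $g_Ne^{-zg_N}$ only within $\ell^{-2}$ of $\partial I$. Hence
$$-\Lambda_N'(z)=\Pi(ge^{-zg})\,\Lambda_N(z)+o(1).$$
The error tends to zero for each $z$, and it is bounded uniformly in $z$ by (7.3). Integrating, with dominated convergence,
$$\lim_{N\to\infty}\mathbb Ee^{-\Xi_N(g)}=\lim_{N\to\infty}\Lambda_N(1)=\exp\big(-\Pi(1-e^{-g})\big).$$
This is the Laplace functional of the Poisson process with intensity Π. Since no mass escapes to $t=+\infty$, Theorem B follows for (1.1).

For CβE, the same argument applies in the coordinate $\lambda=\tan(\theta/2)$. On the good event of Step 2,
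$$\rho(\lambda_i)(\lambda_{i+1}-\lambda_i)=\frac{\theta_{i+1}-\theta_i}{2\pi}\big(1+O(\ell/N)\big).$$
So case (U) gives the claimed convergence on every arc $[-\pi+\varepsilon,\pi-\varepsilon]$. By rotation invariance, the remaining arc carries a point with $t_i\ge t$ with limiting probability $O(\varepsilon e^{-t})$. Letting $\varepsilon\to0$ completes the proof. ∎

### Proof of Corollary C

The GOE is (1.1) with β = 1 and $V=x^2/2$. Case (R) applies with
$$q=1,\qquad\rho_I=\frac{\sqrt{4-u^2}}{2\pi},\qquad d_u=\frac u{2\pi\sqrt{4-u^2}} .$$
This gives the statement for the GOE.

For a real symmetric generalized Wigner matrix, [LLM, Corollary 2.6] gives $c>0$ such that, for smooth $F$,
$$\big|\mathbb E F(N\mathfrak m_k/\sqrt\ell)-\mathbb E_{\rm GOE}F(N\mathfrak m_k/\sqrt\ell)\big|\le CN^{-c}\|F\|_{C^5}.$$
The variable $t_{(k)}$ is an affine function of $N\mathfrak m_k/\sqrt\ell$ with slope $O(\ell)$. So the expectations of a smooth compactly supported function of $t_{(k)}$ in the two ensembles differ by $O(\ell^5N^{-c})$. The limit laws therefore agree. ∎
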